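\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\re}{\mathbb R}
\newcommand{\DD}{\mathbb D}
\newcommand{\Ar}{\mathcal A}
\newcommand{\pd}{\partial}
\newcommand{\db}{\bar\partial}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\arccot}{arccot}
\DeclareMathOperator{\arcsinh}{arcsinh}
\DeclareMathOperator{\Rea}{Re}
\DeclareMathOperator{\Ima}{Im}

\title[Sharp estimates for arbitrary phase]{Sharp estimates for the two-dimensional Lagrangian mean curvature equation with arbitrary phase}
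\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove interior Hessian and gradient estimates for the two-dimensional Lagrangian mean curvature equation for every Lipschitz phase, with no condition on its sign or on its zero set. The Hessian bound is exponential in the gradient, the gradient bound is quadratic in the oscillation, and both rates are optimal. Among moduli of continuity of logarithmic type, a Hessian estimate holds exactly when the modulus of the phase satisfies the Osgood condition. For all these phases, viscosity solutions are classical, the comparison principle holds, and the Dirichlet problem is uniquely solvable on strictly convex domains.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the Lagrangian mean curvature equation in the plane,
\begin{equation}\label{s}
\arctan\lambda_1+\arctan\lambda_2=\Theta(x),
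\end{equation}
in which $\lambda_1,\lambda_2$ denote the eigenvalues of $D^2u$ and the phase $\Theta$ may take any values in $(-\pi,\pi)$. By Harvey-Lawson \cite{HL}, the gradient graph $L=(x,Du(x))\subset\mathbb C^2$, with its induced metric $g=I+(D^2u)^2$, has mean curvature $\vec H=J\nabla_g\Theta$. Solutions of \eqref{s} satisfy
\begin{equation}\label{poly}
\cos\Theta\,\Delta u+\sin\Theta\,(\det D^2u-1)=0,
\end{equation}
so the Monge-Amp\`ere term changes sign at the critical value $\Theta=0$.

Bhattacharya-Shankar-Wall \cite[Theorem 1.1]{BSW} obtained, by doubling and compactness, an interior Hessian estimate for sign-changing phases that are $C^2$ and satisfy $D\Theta=0$ on $\{\Theta=0\}$. This excludes a transversal crossing such as $\Theta=x_1$. Our first result removes both hypotheses and gives the optimal bound.

\begin{theorem}\label{thm1}
Let $u$ be a smooth solution of \eqref{s} in $B_R\subset\re^2$, and set $M=\sup_{B_R}|Du|$ and $\Lambda=\sup_{B_R}|D\Theta|$. Then, with an absolute constant $C$,
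\begin{equation}\label{main}
|D^2u(0)|\le C\Big(1+\frac MR\Big)\exp\Big[C\Big(\frac{|\sin\Theta(0)|}{R}+\Lambda\Big)M\Big].
\end{equation}
\end{theorem}

\begin{remark}
For $\Theta\equiv0$, \eqref{main} is the linear estimate for harmonic functions. Examples in the Appendix show that each of the two terms in the exponent is needed and has the right order.
\end{remark}

The gradient estimate requires only continuity of the phase.

\begin{theorem}\label{thm2}
Let $u\in C^2(B_R)$ solve \eqref{s}, and set $\mu=1+R^{-2}\osc_{B_R}u$. Let $0<\delta\le1/10$ be such that $|\Theta(x)-\Theta(x')|\le1/(10\mu)$ whenever $|x-x'|\le\delta R$. Then $|Du(0)|\le2R\mu/\delta$. In particular, if $\Theta$ has Lipschitz constant $\Lambda$, then
\begin{equation}\label{grad}
|Du(0)|\le20R\mu(1+\Lambda R\mu).
\end{equation}
\end{theorem}

\begin{remark}
Theorems \ref{thm1} and \ref{thm2} together give
\begin{equation}\label{oscbd}
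|D^2u(0)|\le\exp\Big[C(1+\Lambda R)^2\big(1+R^{-2}\osc_{B_R}u\big)^2\Big].
\end{equation}
The square of the oscillation is optimal in both \eqref{grad} and \eqref{oscbd}; see the Appendix. It is caused by the change of sign, since for $\Theta\ge0$ the first power suffices (Remark \ref{onesign}).
\end{remark}

Hessian estimates fail for H\"older phases \cite[Remark 1.3]{B21}. The threshold, however, lies beyond the Lipschitz class. By a \emph{modulus} we mean a continuous, increasing, concave function $\omega$ on $[0,\infty)$ with $\omega(0)=0$. We say that it is of \emph{logarithmic type} if $\omega(t^2)\le C_\omega t\,\omega(t)$ for $0<t\le1$.

\begin{theorem}\label{thm3}
Let $\omega$ be a modulus of logarithmic type that satisfies the Osgood condition
\begin{equation}\label{osgood}
\int_0^1\frac{dt}{\omega(t)}=\infty.
\end{equation}
If $u$ is a smooth solution of \eqref{s} in $B_1$ with $\osc_{B_1}u\le K$ and $|\Theta(x)-\Theta(x')|\le\omega(|x-x'|)$, then
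\[
|D^2u(0)|\le C(K,\omega).
\]
This estimate is false for every modulus that violates \eqref{osgood}.
\end{theorem}

\begin{remark}
Thus the estimate holds if $\omega(t)=t\log\frac1t$ near $0$, and fails if $\omega(t)=t(\log\frac1t)^{1+\epsilon}$. Ding \cite[Appendix II]{Ding} describes, for any $\phi$ with $\phi(0+)=\infty$, solutions with $|D\Theta_\epsilon|\le\phi(|x|+\epsilon)$ and $|D^2u_\epsilon(0)|\to\infty$. For $\phi(t)=\log(4/t)$ such phases are uniformly log-Lipschitz, so by Theorem \ref{thm3} a planar family of this kind cannot have bounded oscillation.
\end{remark}

\begin{theorem}\label{thm4}
Let $\Omega\subset\re^2$ be a bounded domain. Suppose that $\Theta:\Omega\to(-\pi,\pi)$ is locally Lipschitz or, more generally, has on each compact subset a modulus of logarithmic type satisfying \eqref{osgood}.
\begin{enumerate}
\item[(a)] Every continuous viscosity solution of \eqref{s} is in $C^2(\Omega)$. If $\Theta$ is locally Lipschitz, it is in $W^{3,p}_{loc}\cap C^{2,\alpha}_{loc}$ for all $p<\infty$ and $\alpha<1$.
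\item[(b)] If $v$ is an upper semicontinuous subsolution and $w$ is a lower semicontinuous supersolution, both defined on $\overline\Omega$, and $v\le w$ on $\pd\Omega$, then $v\le w$ in $\Omega$.
\item[(c)] If $\Omega$ is strictly convex and $\sup|\Theta|<\pi$, then for each $\phi\in C^0(\pd\Omega)$ there is exactly one solution $u\in C^2(\Omega)\cap C^0(\overline\Omega)$ of \eqref{s} with $u=\phi$ on $\pd\Omega$.
\end{enumerate}
\end{theorem}

\begin{remark}
For continuous phases that avoid the critical value, comparison and solvability are due to Cirant-Payne \cite{CP} and Harvey-Lawson \cite{HL21}, and the latter asked about general phases. For merely continuous phases, Brustad \cite{Br} disproved comparison, and Bhattacharya-Ogden \cite{BO} recently disproved uniqueness, already in the plane. Some regularity of $\Theta$ is therefore necessary in (b).
\end{remark}

In dimension $n$, the phase is called critical or supercritical when $|\Theta|\ge(n-2)\pi/2$. For constant phases in this range, Hessian estimates go back to Heinz \cite{He} in the plane. Explicit exponential bounds were found by Warren-Yuan \cite{WY09} for $n=2$ and by Wang-Yuan \cite{WY14} in general. For $n\ge3$ and subcritical phases there are singular solutions, by Nadirashvili-Vl\u{a}du\c{t} \cite{NV} and Wang-Yuan \cite{WY13}. Hence a theorem covering the whole range of phases is not possible for $n\ge3$.

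For variable phases with bounded second derivatives, see Bhattacharya \cite{B21,B22} and Lu \cite{Lu} for Hessian estimates, and Bhattacharya-Mooney-Shankar \cite{BMS} for gradient estimates. Zhou \cite{Zhou} treated supercritical Lipschitz phases. Ding \cite{Ding} proved a non-explicit Hessian estimate for Lipschitz $\Theta\ge(n-2)\pi/2$ and $n\ge2$, and Chen-Zhou-Zhu \cite{CZZ} recently proved the matching gradient estimate for $n\ge3$. In all of these works the phase stays on one side of the critical value. The results closest to ours are those of \cite{BSW} and \cite{Ding}.

The obstacle at a transversal crossing is that the Jacobi inequality of \cite{BSW} has an error of size $|D\Theta|^2/|\sin\Theta|$. We use a first order inequality in its place. In isothermal coordinates on $L$, the complex gradient of $x\cdot e$ has no zeros, and its logarithm is holomorphic up to an error controlled by $|D\Theta|$ alone. The use of such coordinates comes from the Lewy-Heinz theory of Monge-Amp\`ere equations \cite{He,Sc}, and the removal of the error by a Cauchy transform is the similarity principle of Carleman, Bers, and Vekua. The sharp exponent results from an energy bound that is linear in $M$, although the area of $L$ may be quadratic.

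For Theorem \ref{thm3} the phase cannot be differentiated. We compare $L$ with a vertical Lagrangian cylinder of the same phase and prove a nonlinear Harnack inequality for their separation. An Osgood-type integral plays a similar role in Julin's Harnack inequality \cite{Ju}. Theorem \ref{thm2} is proved by the two-point method of Ishii-Lions \cite{IL}.

\subsection*{Organization} Section \ref{sec_prel} fixes notation and lists the classical results we use. Section \ref{sec_cr} contains the two Cauchy-Riemann inequalities, and Section \ref{sec_vol} the integral bounds. Theorem \ref{thm2} is proved in Section \ref{sec_grad}, Theorems \ref{thm1} and \ref{thm3} in Section \ref{sec_main}, and Theorem \ref{thm4} in Section \ref{sec_dir}. The examples are in the Appendix.

\section{Preliminaries}\label{sec_prel}

We write $B_r=B_r(0)$, $\Theta_0=\Theta(0)$, $s=|\sin\Theta_0|$, $z_k=x_k+iu_k$, and $V=\sqrt{\det g}$. Area and length with respect to $g$ are denoted by $|\cdot|_g$. Unless stated otherwise, $C$ is an absolute constant that may change from line to line.

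Equation \eqref{s} gives
\begin{equation}\label{det}
\det(I+iD^2u)=1-\det D^2u+i\Delta u=Ve^{i\Theta}.
\end{equation}
The matrix $a=Vg^{-1}$ is positive definite, with $\det a=1$ and $2\le\tr a\le2V$. Since $g=(I+iD^2u)(I-iD^2u)$, we have
\[
a(I+iD^2u)=V(I-iD^2u)^{-1}=e^{i\Theta}\cof(I-iD^2u).
\]
Taking real parts, and writing $*$ for the Hodge star of $g$, we get
\begin{equation}\label{a}
a=\cos\Theta\,I+\sin\Theta\,\cof D^2u,\qquad *dx_1=a^{11}dx_2-a^{12}dx_1=\Rea(e^{-i\Theta}dz_2).
\end{equation}
The columns of $\cof(I-iD^2u)$ are divergence free. Therefore
\begin{equation}\label{divz}
\dv_g(e^{-i\Theta}\nabla_gz_k)=0,\qquad\text{that is,}\qquad\Delta_gz_k=ig^{jl}\Theta_j\pd_lz_k.
\end{equation}
By the Gauss equation, the curvature of $g$ satisfies $K_g\le|\vec H|^2\le|D\Theta|^2$.

Let $\DD_t(\zeta_0)$ denote a disc in the complex $\zeta$-plane, with $\DD_t=\DD_t(0)$ and $\DD=\DD_1$. If $u$ is smooth on $\overline B_r$, the uniformization theorem provides an orientation preserving diffeomorphism
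\[
X:\DD\to B_r,\qquad X(0)=0,\qquad X^*g=\rho^2|d\zeta|^2.
\]
We call these \emph{isothermal coordinates on $B_r$}, and regard functions on $B_r$ as functions of $\zeta$. We put $\pd=\pd_\zeta$, $\db=\pd_{\bar\zeta}$, and $\Ar(E)=\int_E\rho^2$. Recall that $\Delta_\zeta\log\rho=-K_g\rho^2$.

We use the following classical facts.
\begin{enumerate}
\item[(F1)] If $h$ is holomorphic in a disc and $|\Ima h|\le b$, then the oscillation of $h$ on a smaller concentric disc is at most $Cb$, where $C$ depends on the ratio of the radii.
\item[(F2)] If $w$ solves a linear system $\dv(A\,Dw)=0$ whose coefficients are $C^\alpha$ and satisfy the Legendre condition, then $|Dw|\le C\|Dw\|_{L^2}$ on compact subsets. Here $C$ depends on the subset, the ellipticity, $\alpha$, and $\|A\|_{C^\alpha}$ \cite[Chapter 5]{GM}.
\item[(F3)] Let $u$ be a smooth solution of a uniformly elliptic equation $F(D^2u)=f$ on a disc in $\re^2$, and let $\alpha>0$ be small in terms of the ellipticity. Then $u$ has interior $C^{2,\alpha}$ bounds in terms of $\|u\|_{L^\infty}$ and $\|f\|_{C^\alpha}$; see \cite{Ni} and \cite[Theorem 8.1]{CC}. If $u$ is smooth up to the boundary, it has a global $C^{2,\alpha}$ bound in terms of $\|u\|_{C^2}$ and smooth norms of $f$ and of the boundary data; see \cite{Ni} and \cite[Section 17.3]{GT}.
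\end{enumerate}
Fact (F3) applies to \eqref{s} once $D^2u$ is bounded, since $\arctan$ may then be modified outside a bounded interval.

\section{Two Cauchy-Riemann inequalities}\label{sec_cr}

For a unit vector $e$, let $x_e=x\cdot e$ and $f_e=2\pd x_e$. We abbreviate $f_{e_j}$ to $f_j$. Since $|f_e|=\rho|\nabla_gx_e|>0$, the function $f_e$ has a smooth logarithm on $\DD$.

\begin{lemma}\label{cr1}
If $u$ is a smooth solution of \eqref{s} and $|D\Theta|\le\Lambda$, then $|\db\log f_e|\le\frac12\Lambda\rho$.
\end{lemma}

\begin{proof}
The real part of \eqref{divz} gives
\[
\Delta_gx_e=-D\Theta\cdot g^{-1}D^2u\,e=-\big(g^{-1/2}D^2u\,D\Theta\big)\cdot\big(g^{-1/2}e\big).
\]
The symmetric matrix $g^{-1/2}D^2u$ has eigenvalues $\lambda_j/\sqrt{1+\lambda_j^2}\in(-1,1)$. Hence $|\Delta_gx_e|\le\Lambda|\nabla_gx_e|$, and the lemma follows from $\db f_e=\frac12\rho^2\Delta_gx_e$.
\end{proof}

The second inequality involves no derivative of the phase. It is needed only for Theorem \ref{thm3}.

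\begin{lemma}\label{cr2}
Let $u$ be a smooth solution of \eqref{s} in $B_2$, where $\Theta$ has modulus $\omega$ and $|\Theta-\Theta_0|\le1$. There is a real function $Q\in C^1(B_1)$ such that $\xi=x_1+iQ$ vanishes at the origin and nowhere else, and in isothermal coordinates on $B_1$,
\[
|D_\zeta\xi|\le C\rho,\qquad|\db\xi|\le C\rho\,\omega(|\xi|).
\]
\end{lemma}

\begin{proof}
Define real functions $p,q$ by $q+ip=e^{-i\Theta_0}(z_2-z_2(0))$. Then $|dp|_g,|dq|_g\le1$ and $x_2=q\cos\Theta_0-p\sin\Theta_0$. By \eqref{a},
\begin{equation}\label{star}
*dx_1=\cos(\Theta-\Theta_0)\,dq+\sin(\Theta-\Theta_0)\,dp.
\end{equation}
Let $\vartheta(t)=\Theta(0,t)-\Theta_0$ for $|t|\le1$, extended continuously by constants. By Peano's theorem there is $q_0\in C^1(\re)$ with $q_0(0)=0$ and
\[
q_0'(t)=-\tan\beta(t),\qquad\text{where }\beta(t)=\vartheta\big(q_0(t)\cos\Theta_0-t\sin\Theta_0\big).
\]
We have $|\beta|\le1$, so $\cos\beta\ge1/2$ and $|q_0'|\le2$. In particular $\beta$ has modulus $C\omega$. Put $v=q-q_0(p)$. Then
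\[
\cos\beta(p)\,dv=\cos\beta(p)\,dq+\sin\beta(p)\,dp,\qquad|\Theta-\Theta_0-\beta(p)|\le\omega(|x_1|)+\omega(|v|),
\]
the inequality because $\beta(p)=\vartheta(x_2-v\cos\Theta_0)$. Comparing with \eqref{star}, we obtain
\begin{equation}\label{dv}
|\cos\beta(p)\,dv-*dx_1|_g\le2\omega(|x_1|)+2\omega(|v|).
\end{equation}
At any zero of $v$ on the segment $\{x_1=0\}$, \eqref{dv} gives $\cos\beta(p)\,v_{x_2}=a^{11}>0$. So the origin is the only such zero.

Now define $Q=\int_p^{p+v}\cos\beta(t)\,dt$. Then $|v|/2\le|Q|\le|v|$, so $\xi$ vanishes exactly at the origin, and
\[
dQ=\cos\beta(p)\,dv+\big(\cos\beta(p+v)-\cos\beta(p)\big)(dp+dv).
\]
Thus $|dQ|_g\le C$, and \eqref{dv} gives $|dQ-*dx_1|_g\le C\omega(|\xi|)$. Finally, $2|\db\xi|=\rho\,|dQ-*dx_1|_g$.
\end{proof}

\section{Volume and energy bounds}\label{sec_vol}

In this section we assume that
\begin{equation}\label{norm}
u\text{ is a smooth solution of \eqref{s} in }B_2,\qquad|Du|\le M,\qquad|\Theta-\Theta_0|\le1.
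\end{equation}
Whenever $\Lambda$ appears, we also assume $|D\Theta|\le\Lambda$.

\subsection{Bounds on the gradient graph}

\begin{lemma}\label{vol}
For every smooth open set $U\Subset B_2$ and every $0<r\le1$,
\begin{align}
|U|_g&\le|\pd U|_g^2,\label{iso}\\
|B_1|_g&\le C(1+M)^2,\label{area}\\
\int_{B_r}\tr a\,dx&\le Cr^2\Big(1+\Lambda M+\frac{sM}r\Big).\label{energy}
\end{align}
\end{lemma}

\begin{proof}
By \eqref{det} and $\cos1>1/2$, we have $V\,dx\le2\Rea(e^{-i\Theta_0}dz_1\wedge dz_2)$. Integrate over $U$ and apply Stokes' theorem. A boundary curve of length $\ell$ through a point $P$ contributes at most $2|\oint(z_1-z_1(P))\,dz_2|\le\ell^2$. This proves \eqref{iso}.

The same pointwise inequality reads $V\le2\cos\Theta_0(1-\det D^2u)+2\sin\Theta_0\,\Delta u$. As in \cite[Section 5.2]{BSW}, we use
\[
\det D^2u=(u_1u_2)_{12}-\tfrac12(u_1^2)_{22}-\tfrac12(u_2^2)_{11}.
\]
Multiplying by a cutoff and integrating by parts gives \eqref{area}.

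Lastly, let $\chi$ be a cutoff in $B_{2r}$ with $\chi=1$ on $B_r$ and $|D\chi|\le2/r$. By \eqref{a},
\[
\int\chi\tr a\,dx=\int\big(2\chi\cos\Theta-D(\chi\sin\Theta)\cdot Du\big)\,dx.
\]
Since $|\sin\Theta|\le s+2\Lambda r$ on $B_{2r}$, \eqref{energy} follows.
\end{proof}

\subsection{Consequences in isothermal coordinates}

Take isothermal coordinates on $B_r$, where $r\le1$. By \eqref{iso} and the Cauchy-Schwarz inequality, $A(t)=\Ar(\DD_t(\zeta))$ satisfies $A(t)\le2\pi tA'(t)$. With $\gamma=1/(4\pi)$, this gives
\begin{equation}\label{morrey}
\Ar(\DD_t(\zeta))\le(t/t')^{2\gamma}\Ar(\DD_{t'}(\zeta))\qquad\text{if }t\le t'\text{ and }\DD_{t'}(\zeta)\subset\DD.
\end{equation}

\begin{lemma}\label{cauchy}
Let $\DD_{2t}(\zeta_0)\subset\DD$, and let $W\in C^1(\DD)$ satisfy $|\db W|\le\Lambda\rho$. Then $W=h+S$ on $\DD_t(\zeta_0)$, where $h$ is holomorphic and $|S|\le C\Lambda\,\Ar(\DD_{2t}(\zeta_0))^{1/2}$.
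\end{lemma}

\begin{proof}
Let $S(\zeta)=\frac1\pi\int_{\DD_t(\zeta_0)}\db W(w)(\zeta-w)^{-1}d^2w$, so that $W-S$ is holomorphic. For $\zeta\in\DD_t(\zeta_0)$ and $\tau\le2t$, \eqref{morrey} and the Cauchy-Schwarz inequality give
\[
\int_{\DD_t(\zeta_0)\cap\DD_\tau(\zeta)}\rho\le C\tau(\tau/t)^\gamma\Ar(\DD_{2t}(\zeta_0))^{1/2}.
\]
Summing over dyadic annuli centered at $\zeta$ proves the bound.
\end{proof}

\begin{lemma}\label{factor}
With $A=|B_r|_g$, we have $\rho(0)\le C\sqrt A\,(1+\Lambda\sqrt A)^{1/\gamma}$.
\end{lemma}

\begin{proof}
Let $l(t)$ be the mean of $\log\rho$ over $\pd\DD_t$. From $\Delta_\zeta\log\rho\ge-\Lambda^2\rho^2$ and \eqref{morrey} we get $l'(t)\ge-\Lambda^2At^{2\gamma-1}$. So $\log\rho(0)\le l(t)+C$ for $t<t_0=(1+\Lambda\sqrt A)^{-1/\gamma}$. Averaging over $\DD_{t_0}$ and using Jensen's inequality yields $\rho(0)^2\le CA/t_0^2$.
\end{proof}

The next lemma is the length-area argument of Courant and Lebesgue.

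\begin{lemma}\label{position}
Let $\eta$ be a Lipschitz function with compact support in $B_r$, equal to $1$ on $\overline B_{r'}$. Then for all $x\in\overline B_{r'}$,
\[
\log\frac1{1-|X^{-1}(x)|}\le\pi\int_{B_r}|D\eta|^2\tr a\,dx.
\]
\end{lemma}

\begin{proof}
After rotating $\zeta$, assume $X^{-1}(x)=t_*\in(0,1)$. For $1-t_*<t<1$, the arc $\Gamma_t=\DD\cap\pd\DD_t(1)$ meets the connected set $X^{-1}(\overline B_{r'})$ and has length at most $\pi t$. As $\eta$ takes the values $0$ and $1$ on it, $\int_{\Gamma_t}|D_\zeta\eta|^2\ge1/(\pi t)$. Integrate in $t$ and use $\int_\DD|D_\zeta\eta|^2=\int_{B_r}a^{jl}\eta_j\eta_l\,dx$.
\end{proof}

\section{The gradient estimate}\label{sec_grad}

\begin{proof}[Proof of Theorem \ref{thm2}]
By the scaling $u(Rx)/R^2$ we may take $R=1$. Let $\varphi(t)=\mu(2t/\delta-t^2/\delta^2)$, and consider
\[
\Psi(x,x')=u(x)-u(x')-\varphi(|x-x'|)-4\mu|x|^2\qquad\text{for }|x|\le\tfrac12,\ |x-x'|\le\delta.
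\]
If $\Psi\le0$, then taking $x=0$ and $x'\to0$ gives $|Du(0)|\le2\mu/\delta$.

Suppose instead that $\Psi$ has a positive maximum at $(x,x')$. Then $|x|<1/2$ and $0<|x-x'|<\delta$. Rotate so that $x-x'$ is parallel to $e_1$, and set
\[
A=D^2u(x),\qquad B=D^2u(x'),\qquad K=2\mu/\delta^2\ge200\mu,\qquad E=8\mu.
\]
If $\xi-\eta$ is parallel to $e_1$, the second derivative test in the direction $(\xi,\eta)$ gives
\begin{equation}\label{two}
A\xi\cdot\xi-B\eta\cdot\eta\le-K|\xi-\eta|^2+E|\xi|^2.
\end{equation}
In particular, $B_{11}\ge K$ and $A_{11}\le-(K-E)$.

\textbf{Case 1.} $B$ is positive definite. Then $\Theta(x')\ge\arctan K$ and $\Theta(x)\le\frac\pi2-\arctan(K-E)$.

\textbf{Case 2.} $B\eta\cdot\eta\le0$ for some $\eta\ne0$. Then $\eta_2\neq0$, so any $\xi$ can be paired in \eqref{two} with a multiple of $\eta$. This shows $A\le EI$. Hence $\Theta(x)\le\arctan E-\arctan(K-E)$, while $\Theta(x')\ge\arctan K-\frac\pi2$.

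In both cases,
\begin{align*}
\Theta(x')-\Theta(x)&\ge\arccot E-\arccot K-\arccot(K-E)\\
&\ge\frac1\mu\Big(\frac19-\frac1{200}-\frac1{192}\Big)>\frac1{10\mu},
\end{align*}
contrary to the choice of $\delta$. For \eqref{grad}, take $1/\delta=10(1+\Lambda R\mu)$.
\end{proof}

\begin{remark}\label{onesign}
In any dimension $n\ge2$, suppose that $\Theta=\sum_j\arctan\lambda_j\ge(n-2)\pi/2$. Then $|Du(0)|\le2R\mu/\delta$ as soon as $\delta\le1/(5n)$ and $|\Theta(x)-\Theta(x')|\le1$ for $|x-x'|\le\delta R$. Indeed, in the proof above $A$ has an eigenvalue at most $-(K-E)$, so the phase condition forces the other $n-1$ to be at least $K-E$. Their eigenvectors span a complement of $e_1$. Choosing $\xi$ in this span, \eqref{two} gives $B\eta\cdot\eta\ge(K-2E)(|\eta|^2-\eta_1^2)$ for all $\eta$. Thus $\Theta(x')-\Theta(x)\ge\frac\pi2-\frac n{K-2E}>1$, a contradiction. This bound is linear in the oscillation, and it extends the gradient estimates of \cite{BMS,CZZ} to continuous phases.
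\end{remark}

\section{Proof of the Hessian estimates}\label{sec_main}

\subsection{Lipschitz phases}

\begin{proof}[Proof of Theorem \ref{thm1}]
We first assume \eqref{norm} with $\Lambda\le1/2$. Put
\[
m=1+M,\qquad N=1+(s+\Lambda)m,\qquad d=\frac{sm}N\in[0,1).
\]
Rotate so that $D^2u(0)$ is diagonal, with $\lambda_1=u_{11}(0)$ either one of the eigenvalues. We claim that
\begin{equation}\label{claim}
|\lambda_1|\le me^{CN}.
\end{equation}
By \eqref{energy},
\begin{equation}\label{en2}
\int_{B_r}\tr a\,dx\le CNr^2\qquad\text{for }d/2\le r\le1.
\end{equation}
Let $j_0=\lceil C_0N\rceil$ and $\delta=2^{-j_0-1}$, where the absolute constant $C_0$ is fixed in Case 1.

\textbf{Case 1.} Suppose that $d\le\delta$. Take isothermal coordinates on $B_1$. Let $\eta$ equal $1$ on $\overline B_\delta$, vanish outside $B_{1/2}$, and be affine in $\log|x|$ in between. By \eqref{en2},
\[
\int|D\eta|^2\tr a\,dx\le\frac C{j_0^2}\sum_{j=1}^{j_0}4^j\int_{B_{2^{-j}}}\tr a\,dx\le\frac{CN}{j_0}\le\frac C{C_0}.
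\]
By Lemma \ref{position}, we can fix $C_0$ so that $X^{-1}(\overline B_\delta)\subset\overline\DD_{1/4}$. Then $x_1$ takes the values $0$ and $\delta$ in $\overline\DD_{1/4}$, so $|f_1(\zeta_*)|\ge\delta\ge e^{-CN}$ at some $\zeta_*\in\overline\DD_{1/4}$.

By Lemmas \ref{cr1} and \ref{cauchy} and by \eqref{area}, we have $\log f_1=h+S$ on $\DD_{1/2}$, with $h$ holomorphic and $|S|\le C\Lambda m\le CN$. Moreover,
\[
\int_\DD|f_1|^2=\int_{B_1}a^{11}dx\le CN.
\]
The mean value inequality for $e^h$ now gives $\Rea h\le C_1N$ on $\DD_{3/8}$, with $C_1$ absolute. The nonnegative harmonic function $C_1N-\Rea h$ is at most $CN$ at $\zeta_*$. By Harnack's inequality it is at most $CN$ at $0$, and so $|f_1(0)|\ge e^{-CN}$. Lemma \ref{factor} gives $\rho(0)\le CmN^{1/\gamma}$. Therefore
\[
\sqrt{1+\lambda_1^2}=\frac1{|\nabla_gx_1(0)|}=\frac{\rho(0)}{|f_1(0)|}\le me^{CN}.
\]

\textbf{Case 2.} Suppose that $d>\delta$. Take isothermal coordinates on $B_r$ with $r=d/2$. Since $\Lambda d\le s$, we have $|\sin\Theta|\ge s/2$ on $B_r$. By \eqref{det} and \eqref{a}, $V\sin^2\Theta=\tr a-2\cos\Theta\le2\tr a$. Hence \eqref{en2} gives
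\begin{equation}\label{smallarea}
\Lambda^2|B_r|_g\le CN\Lambda^2r^2/s^2\le CN.
\end{equation}
The Jacobian of $X$ does not vanish, so $f_2/f_1$ is never real. Thus there is a branch $W=\log(f_2/f_1)$ with $|\Ima W|<\pi$, and $|\db W|\le\Lambda\rho$ by Lemma \ref{cr1}. Since $a^{11}a^{22}\ge\det a=1$,
\[
\Rea W=\tfrac12\log(a^{22}/a^{11})\le\log a^{22},\qquad\text{with equality at the origin.}
\]
By \eqref{en2}, there is $x_*\in B_{r/2}$ with $\tr a(x_*)\le CN$. We may rotate $\zeta$ so that $X^{-1}(x_*)=t_*\in[0,1)$. Lemma \ref{position} with a standard cutoff, together with \eqref{en2}, gives $\log\frac1{1-t_*}\le CN$.

Let $t_j=1-(7/8)^j$ and $r_j=(1-t_j)/4$. At most $CN$ of the intervals $[t_j,t_{j+1}]$ are needed to cover $[0,t_*]$, and $t_{j+1}-t_j=r_j/2$. The discs $\DD_{2r_j}(t_j)$ lie in $\DD$, and no point belongs to more than nine of them. Applying Lemma \ref{cauchy} on $\DD_{r_j}(t_j)$ and then (F1), we get
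\[
\osc_{[t_j,t_{j+1}]}\Rea W\le C+C\Lambda\,\Ar(\DD_{2r_j}(t_j))^{1/2}.
\]
We sum in $j$ and use the Cauchy-Schwarz inequality and \eqref{smallarea}:
\[
\log a^{22}(0)\le\log(CN)+CN+C\big(N\Lambda^2|B_r|_g\big)^{1/2}\le CN.
\]
Since $0<a^{22}(0)=\cos\Theta_0+\lambda_1\sin\Theta_0$, we obtain $s|\lambda_1|\le e^{CN}$. As $1/s=m/(dN)\le m/\delta\le me^{CN}$, this proves \eqref{claim}.

In the general case, apply \eqref{claim} to $\tilde u(x)=u(r_0x)/r_0^2$ with $r_0=\frac12\min\{R,1/\Lambda\}$. This function satisfies \eqref{norm} with $\tilde\Lambda=\Lambda r_0\le1/2$ and $\tilde M=M/r_0\le2M/R+2\Lambda M$. Hence
\[
\tilde m\le2(1+M/R)e^{\Lambda M},\qquad\tilde N\le3+2sM/R+3\Lambda M,
\]
and \eqref{main} follows.
\end{proof}

\subsection{Osgood phases}

\begin{proof}[Proof of Theorem \ref{thm3}]
The last assertion is proved in the Appendix. In this proof, constants may depend on $K$ and $\omega$. By Theorem \ref{thm2}, $|Du|\le C$ on $B_{1/2}$. After dilating a small ball, we may assume \eqref{norm} with $M\le C$; the phase still has modulus $\omega$. Let $D^2u(0)$ be diagonal with $\lambda_1=u_{11}(0)$, and take isothermal coordinates on $B_1$.

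\textit{Step 1. An upper bound for $\rho$.} By \eqref{area}, Lemma \ref{position}, and $\tr a\le2V$, we have $X^{-1}(\overline B_{1/2})\subset\DD_{t_0}$ for some $t_0=t_0(K,\omega)<1$. Let $t_1=(1+t_0)/2$. By \eqref{morrey} and Morrey's growth theorem \cite[Theorem 7.19]{GT}, $X$ is bounded in $C^\gamma_{loc}(\DD)$. A modulus of logarithmic type satisfies $\omega(t)\le C\sqrt t$ for $t\le1$, by \eqref{kdouble} below. So $\Theta\circ X$ is bounded in $C^{\gamma/2}_{loc}(\DD)$. By \eqref{divz} and conformal invariance,
\[
\dv_\zeta\big(e^{-i(\Theta-\Theta_0)}D_\zeta z_k\big)=0.
\]
This is a system for $(x_k,u_k)$ that satisfies the Legendre condition, because $\cos(\Theta-\Theta_0)\ge1/2$. By (F2), $\rho\le C$ on $\DD_{t_1}$.

\textit{Step 2. A holomorphic Osgood integral.} The function $k_0(\tau)=e^\tau\omega(e^{-\tau})$ is nondecreasing on $[0,\infty)$, and \eqref{osgood} says $\int^\infty d\tau/k_0=\infty$. Put $k(\tau)=k_0(\tau)+\tau$. Then also $\int^\infty d\tau/k=\infty$: either $k\le2k_0$ for all large $\tau$, or $k(T)\le2T$, and hence $\int_{T/2}^Td\tau/k\ge1/4$, for arbitrarily large $T$. Since $\omega$ is of logarithmic type, there is $\kappa\ge1$ such that
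\begin{equation}\label{kdouble}
k(2\tau)\le2^\kappa k(\tau),\qquad\text{and so}\qquad k(b\tau)\le(2b)^\kappa k(\tau)\quad\text{for }b\ge1.
\end{equation}
Define a holomorphic function $\Phi$ on $\{\Rea w>0\}$ by
\[
\Phi(1)=0,\qquad\Phi'(w)=\int_1^\infty\Big(1+\frac wt\Big)^{-\kappa-1}d\Big(-\frac1{k(t)}\Big).
\]
For real $\tau\ge1$ we have $\Phi'(\tau)\ge2^{-\kappa-1}/k(\tau)$, so $\Phi(\tau)$ is real and increases to $\infty$. For $|w|\ge1$, we use $|1+w/t|\ge\max\{1,|w|/t\}$ and split the range $t<|w|$ dyadically:
\begin{equation}\label{Phi1}
|\Phi'(w)|\le\frac1{k(|w|)}+\sum_{j\ge0}\frac{2^{-j(\kappa+1)}}{k(2^{-j-1}|w|)}\le\frac C{k(|w|)}.
\end{equation}
Integrating along a circular arc and using $k(\tau)\ge\tau$, we get
\begin{equation}\label{Phi2}
|\Phi(w)-\Phi(|w|)|\le C\qquad\text{for }|w|\ge1,\ \Rea w>0.
\end{equation}

\textit{Step 3. A lower bound for $|f_1(0)|$.} Let $\xi$ be given by Lemma \ref{cr2}. Then $\db\xi(0)=0$, and so $\pd\xi(0)=\pd(\xi+\bar\xi)(0)=f_1(0)\ne0$. Thus $\xi/\zeta$ extends to a continuous function on $\DD$ without zeros. By Step 1, $|\xi|\le C|\zeta|$ on $\DD_{t_1}$. On this disc we can therefore write
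\[
\xi=C_2\,\zeta e^{-G},\qquad\Rea G\ge1,
\]
where $1\le C_2\le C$, and $G$ is continuous, and $C^1$ away from $0$. At $\zeta_*=X^{-1}(e_1/2)\in\DD_{t_0}$ we have $|\xi|\ge1/2$, so we can choose the branch with $|G(\zeta_*)|\le C$. By Lemma \ref{cr2} and \eqref{kdouble},
\[
|\db G|\le C\frac{\omega(|\xi|)}{|\xi|}\le Ck\Big(\Rea G+\log\frac1{|\zeta|}\Big)\le Ck(|G|)\Big(\log\frac e{|\zeta|}\Big)^\kappa.
\]
Let $W=\Phi\circ G$. By \eqref{Phi1} and \eqref{Phi2},
\[
|\db W|\le C\big(\log(e/|\zeta|)\big)^\kappa,\qquad|\Ima W|\le C,\qquad|W(\zeta_*)|\le C.
\]
Since $\db W$ is bounded in $L^4$, its Cauchy transform $S$ over $\DD_{t_1}$ is continuous, with $|S|\le C$. The function $W-S$ is continuous, and holomorphic away from $0$, hence holomorphic in $\DD_{t_1}$. By (F1), $|W(0)|\le C$. Then \eqref{Phi2} gives $\Phi(|G(0)|)\le C$, and so $|G(0)|\le C$ because $\Phi(\tau)\to\infty$. We conclude that $|f_1(0)|=C_2|e^{-G(0)}|\ge1/C$, and $|\lambda_1|\le\rho(0)/|f_1(0)|\le C$.
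\end{proof}

\section{The Dirichlet problem}\label{sec_dir}

To pass from a priori estimates to viscosity solutions, we need smooth solutions with a prescribed sign-changing phase. It is enough to construct them on discs where the phase has small oscillation.

\begin{proposition}\label{disc}
Let $\Theta\in C^\infty(\overline B_1)$ satisfy $|\Theta|<\pi$ and $|\Theta-\Theta_0|\le1$, and let $\phi\in C^\infty(\overline B_1)$. Then \eqref{s} has a solution $u\in C^\infty(\overline B_1)$ with $u=\phi$ on $\pd B_1$.
\end{proposition}

\begin{proof}
We use the continuity method with data $(t\Theta,t\phi)$, $0\le t\le1$, starting from $u=0$. The linearized operator is $\mathcal L=g^{jl}\pd_{jl}$. By Schauder theory and (F3), it suffices to bound $\|u\|_{C^2(\overline B_1)}$ in terms of $\|\phi\|_{C^4}$, $\|\Theta\|_{C^2}$, and $(\pi-\max|\Theta|)^{-1}$. Constants in this proof depend on these quantities.

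\textit{Step 1. The gradient.} For large $A$, the functions $\phi\pm A(1-|x|^2)$ are a supersolution and a subsolution. So $|u-\phi|\le C(1-|x|)$. On the ball $B_R(x)$ with $R=1-|x|$ we then have $\osc u\le CR$, and \eqref{grad} gives $|Du(x)|\le C$.

\textit{Step 2. A barrier.} Let $w$ be $x_1u_2-x_2u_1$ or $x\cdot Du-u$. Suppose that $v=\pm w-\ell$, where $\ell$ is affine with bounded coefficients, and that $v\le0$ on $\pd B_1$ with equality at $x_0$. We claim that the outer normal derivative satisfies
\begin{equation}\label{barrier}
\pm w_\nu(x_0)\ge-C.
\end{equation}
Since $\mathcal Lu_k=\Theta_k$ and $g^{-1}D^2u$ is bounded, $|\mathcal Lv|\le C$. Also $Dv=\pm D^2u\,T+O(1)$, where $T$ is $(-x_2,x_1)$ or $x$. For $|x|\ge1/2$,
\[
\tfrac14\le|T|^2=|g^{-1/2}T|^2+|g^{-1/2}D^2u\,T|^2\le C\big(\tr g^{-1}+|\nabla_gv|^2\big).
\]
Hence $\mathcal Lv\ge-C_1(\tr g^{-1}+|\nabla_gv|^2)$ there, and $\mathcal Le^{C_1v}\ge-C\tr g^{-1}$. For large $A$, the function $e^{C_1v}-1-A(1-|x|^2)$ is a subsolution of $\mathcal L$ on $B_1\setminus B_{1/2}$, is nonpositive on both boundary circles, and vanishes at $x_0$. This gives \eqref{barrier}.

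\textit{Step 3. The Hessian on the boundary.} On $\pd B_1$, the function $|x-x_0|^2=2-2x\cdot x_0$ is affine. So a bounded function on $\pd B_1$ that is touched at $x_0$ by a function with bounded $C^2$ norm, on an arc of definite length, is touched from the same side on all of $\pd B_1$ by an affine function with bounded coefficients.

Let $\tau$ be the unit tangent and $\theta$ the polar angle. On $\pd B_1$ we have $x_1u_2-x_2u_1=\phi_\theta$, so Step 2 bounds $|u_{\tau\nu}|$. Now let $w=x\cdot Du-u$. Then $u_{\tau\tau}=w+\phi+\phi_{\theta\theta}$ is bounded, and $w_\nu=u_{\nu\nu}$. By \eqref{poly} and \eqref{a},
\[
a^{\nu\nu}u_{\nu\nu}=\sin\Theta\,(1+u_{\tau\nu}^2)-\cos\Theta\,u_{\tau\tau},\qquad a^{\nu\nu}=\cos\Theta+\sin\Theta\,u_{\tau\tau}>0.
\]
It remains to bound $m_0=\min_{\pd B_1}a^{\nu\nu}$ from below. Following an idea of Trudinger \cite{Tr}, we work at a minimum point $x_0$.

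If $m_0\le1/2$, then $|\cos\Theta|\le\frac12+C|\sin\Theta|$ at $x_0$, so $|\sin\Theta(x_0)|\ge1/C$. Replacing $u$ by $-u$ if necessary, which leaves $a$ unchanged, we may assume $\sin\Theta\ge1/C$ on an arc of definite length centered at $x_0$. On this arc,
\[
w\ge\frac{m_0-\cos\Theta}{\sin\Theta}-\phi-\phi_{\theta\theta},\qquad\text{with equality at }x_0.
\]
Step 2, applied to $-w$, gives $u_{\nu\nu}(x_0)\le C$. Hence $a^{\tau\tau}=\cos\Theta+\sin\Theta\,u_{\nu\nu}\le C$ at $x_0$, and $m_0\ge1/a^{\tau\tau}(x_0)\ge1/C$ because $\det a=1$. Thus $|D^2u|\le C$ on $\pd B_1$.

\textit{Step 4. The Hessian in the interior.} The proof of \eqref{iso} applies to every smooth open $U\subset B_1$. With Step 3, it gives $|B_1|_g\le C$, and then $|U|_g\le C|\pd U|_g$. For a unit vector $e$, let $b=-\log|\nabla_gx_e|=\log\rho-\log|f_e|$. We have $\Delta_\zeta\log|f_e|=4\Rea\pd(\db\log f_e)$. So Lemma \ref{cr1} and the divergence theorem give, for $U\Subset B_1$,
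\[
-\int_U\Delta_gb\,dv_g\le\Lambda^2|U|_g+\Lambda|\pd U|_g\le C|\pd U|_g.
\]
Apply this to $U_t=\{b>t\}$, where $t$ is a regular value with $\max_{\pd B_1}b<t<\max b$. We get $\int_{\pd U_t}|\nabla_gb|\le C|\pd U_t|_g$. By the coarea formula, the Cauchy-Schwarz inequality, and \eqref{iso},
\[
-\frac d{dt}|U_t|_g=\int_{\pd U_t}\frac1{|\nabla_gb|}\ge\frac{|\pd U_t|_g}C\ge\frac{|U_t|_g^{1/2}}C.
\]
Since $|U_t|_g$ is monotone and almost every $t$ is regular, $\max b\le\max_{\pd B_1}b+C$. As $e$ is arbitrary, $|D^2u|\le C$ on $\overline B_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm4}]
Call a disc $B\Subset\Omega$ \emph{small} if $\osc_B\Theta<1$. We first solve \eqref{s} on a small disc with data $\phi\in C^0(\pd B)$. Mollify $\Theta$, which preserves its modulus, and approximate $\phi$ uniformly by smooth functions. Proposition \ref{disc} gives smooth solutions $u_j$. For each $\epsilon>0$, fix a smooth $\phi_\epsilon$ with $|\phi_\epsilon-\phi|<\epsilon$ on $\pd B$. The barriers of Step 1 give
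\[
|u_j-\phi_\epsilon|\le\epsilon+C_\epsilon\operatorname{dist}(\cdot,\pd B)\qquad\text{for all large }j.
\]
By Theorem \ref{thm3} and (F3), a subsequence converges in $C^2_{loc}(B)$. The limit is a solution $h\in C^2(B)\cap C^0(\overline B)$ equal to $\phi$ on $\pd B$.

If $B=B_r(x_0)$, then $h\pm\epsilon(r^2-|x-x_0|^2)$ are a strict classical supersolution and subsolution. Using them as test functions, we see that $h$ lies above every viscosity subsolution that it dominates on $\pd B$, and likewise below supersolutions.

(a) A continuous viscosity solution $u$ thus agrees on each small disc with the classical solution having the same boundary values. If $\Theta$ is locally Lipschitz, the difference quotients of $u$ solve linear equations with locally equicontinuous coefficients and bounded right-hand sides. The interior $W^{2,p}$ estimate \cite[Theorem 9.11]{GT} gives the remaining assertion.

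(b) Suppose that $c=\max(v-w)>0$. Among the maximum points choose $x_0$ with the largest first coordinate, and let $B=B_r(x_0)$ be small. On $\pd B$ we have $v\le w+c$, with strict inequality at $x_0+re_1$. Insert a continuous function between $v$ and $w+c$ on $\pd B$ and perturb it near that point. This gives distinct continuous functions with $v\le\phi_1\le\phi_2\le w+c$ on $\pd B$. The corresponding classical solutions satisfy $v\le h_1<h_2\le w+c$ in $B$, by the strong maximum principle. This is false at $x_0$.

(c) For $x_0\in\pd\Omega$, choose an affine $\ell$ with $\ell(x_0)=0$ and $\ell>0$ on $\overline\Omega\setminus\{x_0\}$. Fix $A$ with $2\arctan(2A)\ge\sup|\Theta|$. For each $\epsilon>0$ and large $A'$, the functions
\[
\phi(x_0)\pm\big(\epsilon+A'\ell-A|x-x_0|^2\big)
\]
are upper and lower barriers at $x_0$. By (b) and Perron's method \cite[Theorem 4.1]{CIL}, there is a unique viscosity solution in $C^0(\overline\Omega)$ with boundary values $\phi$. It is classical by (a).
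\end{proof}

\section*{Appendix}

All examples are smooth solutions of \eqref{s} on $B_1$.

\subsection*{The two terms in the exponent of \eqref{main}}
Let $u=u(x_1)$ with $u'=\Lambda^{-1}\arcsinh(x_1/\epsilon)$. Then $\Theta=\arccot(\Lambda\sqrt{x_1^2+\epsilon^2})$ satisfies $|D\Theta|\le\Lambda$, and
\[
u''(0)=\Lambda^{-1}\sinh(\Lambda M).
\]
Here $\Lambda$ and $M$ can be prescribed independently.

The second example is of the type that Warren-Yuan \cite{WY09} derive from Finn's minimal surface. For $0<\epsilon<1/2$, let $S=\sqrt{x_1^2+\epsilon^2\cos^2x_2}$ and
\[
v=x_1\arcsinh\frac{x_1}{\epsilon\cos x_2}-S,\qquad Dv=\Big(\arcsinh\frac{x_1}{\epsilon\cos x_2},\ S\tan x_2\Big).
\]
Then $v_{11}=1/S$ and $\det D^2v=1$. For a constant $\Theta\in(0,\pi)$, let $u=(v-\frac12|x|^2\cos\Theta)/\sin\Theta$. We have $\det(I+iD^2u)=e^{i\Theta}(\Delta v-2\cos\Theta)/\sin^2\Theta$, so $u$ has phase $\Theta$. Moreover $M\sin\Theta=\log(1/\epsilon)+O(1)$, and hence
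\[
u_{11}(0)\ge\frac1{2\epsilon\sin\Theta}\ge\frac{e^{M\sin\Theta}}{C\sin\Theta}.
\]

\subsection*{The square of the oscillation in \eqref{grad} and \eqref{oscbd}}
Let $c>0$ be a small absolute constant, let $k$ be large, and put $\epsilon=e^{-ck^2}$. Fix a smooth cutoff $\chi$ supported in $[-1,1]$ and equal to $1$ on $[-\frac12,\frac12]$. Define
\[
u=-ke^{x_2}\cos kx_1+F(x_1),\qquad F(t)=\chi(kt)\Big(t\arcsinh\frac t\epsilon-\sqrt{t^2+\epsilon^2}\Big).
\]
Then
\[
\osc u\le Ck,\qquad u_1\Big(\frac\pi{2k},0\Big)=k^2,\qquad u_{11}(0)\ge e^{ck^2}.
\]
It remains to show that $|D\Theta|\le C$, independently of $k$.

Write $w=F''$ and $E=e^{x_2}$. Where $k|x_1|\le\frac12$, we have $w>0$, $|x_1|w\le1$, and $|w'|\le w^2$. Elsewhere, $|w|\le Cck^3$ and $|w'|\le Ck^4$. By \eqref{det}, $Ve^{i\Theta}=Q+iP$, where
\[
P=(k^3-k)E\cos kx_1+w,\qquad Q=1+k^4E^2+kEw\cos kx_1.
\]
For small $c$ we have $Q\ge(k^4+k|w|)/C$, and so $|P|\le CQ/k$. Regard $\tan\Theta=P/Q$ as a function $T(x,w)$. With $w$ held fixed, $|D_xP|\le Ck^4$ and $|D_xQ|\le CkQ$, so $|D_xT|\le C$. Also
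\[
0<T_w=\frac{1+k^4E^2\sin^2kx_1+k^2E^2\cos^2kx_1}{Q^2}.
\]
Where $k|x_1|\le\frac12$, this gives $|T_ww'|\le C(k^2w^2+k^6)/Q^2\le C$. Elsewhere $T_w\le Ck^{-4}$, and again $|T_ww'|\le C$. Hence $|D\Theta|\le C$.

\subsection*{Necessity of the Osgood condition}
Let $\omega$ be a modulus with $\int_0^1dt/\omega<\infty$. Let $\omega_\epsilon$ be $\omega(\epsilon)$ plus the mollification of $\omega(|\cdot|)$ at scale $\epsilon$. Then $\omega_\epsilon$ is smooth and positive, has modulus $\omega$, and satisfies
\[
\omega(|t|)\le\omega_\epsilon(t)\le\omega(|t|)+2\omega(\epsilon).
\]
Define $u=u(x_1)$ by $u''=1/\omega_\epsilon$ and $u(0)=u'(0)=0$. Its phase $\arccot\omega_\epsilon(x_1)$ has modulus $\omega$, and $|Du|\le\int_0^1dt/\omega$. However, $u''(0)\ge1/(2\omega(\epsilon))\to\infty$ as $\epsilon\to0$.

\end{document}
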